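\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\Cox{\hfill$\Box$}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\L{\Lambda}
\def\eps{\varepsilon}
\def\phi{\varphi}
\def\lr{\leftrightarrow}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1:}}

\begin{document}

\title{The Gibbs threshold of the fuzzy Potts model\\ on $\Z^d$ and on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the fuzzy Potts model on $\Z^d$, $d\geq2$, is Gibbsian if and
only if $\beta\leq\beta_c(r_*)$, where $r_*$ is the size of the smallest fuzzy
class with more than one element. In the translation invariant case it is almost
surely Gibbsian at all temperatures. The main step is a proof of Pisztora's slab
percolation conjecture for Potts models with any number of states. On general
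trees, we characterize the Markov chain Gibbs measures whose fuzzy image is
Gibbsian.
\end{abstract}

\section{Introduction}

A Gibbs measure can lose the Gibbs property under very simple local
transformations \cite{vEFS}. A standard example is the fuzzy Potts model of Maes
and Vande Velde \cite{MVV}. Here the $q$ Potts states are grouped into classes of
sizes $r_1,\ldots,r_s$, and only the class of each spin is observed. We always
assume $1<s<q$ and put
\[
r_*=\min\{r_k:\ r_k\geq2\}\,.
\]

H\"aggstr\"om and K\"ulske \cite{HK} proved that on a tree, some fuzzy Potts
measure is non-Gibbsian exactly when the Potts model has several Gibbs measures.
In mean field they found that the threshold is instead the critical point of a
Potts model on a single class, and they recorded the corresponding statement for
$\Z^d$ as a conjecture. Their mean-field theorem has since been extended to
other interactions \cite{JKRW,JK,HKK}.

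The best results on the lattice are those of H\"aggstr\"om \cite{H} and B\'alint
\cite{Ba}. Let $\beta_c(r)$ be the critical inverse temperature of the $r$-state
Potts model on $\Z^d$. Gibbsianness holds for $\beta<\beta_c(r_*)$, and it fails
beyond the critical point of the free random-cluster model with cluster weight
$r_*$ in a {\em half-space}. The two points are known to agree if $d=2$, if
$r_*=2$, or if $r_*$ is very large. Our main result closes the gap in all cases,
and covers the critical point and all Gibbs measures.

\begin{thm}\label{thm:lattice}
Let $d\geq2$, let $\pi$ be any Gibbs measure for the $q$-state Potts model on
$\Z^d$ at inverse temperature $\beta>0$, and let $\mu$ be the corresponding
fuzzy Potts measure.
\begin{description}
\item{\bf (i)} If $\beta\leq\beta_c(r_*)$, then $\mu$ is Gibbsian.
\item{\bf (ii)} If $\beta>\beta_c(r_*)$, then $\mu$ is non-Gibbsian.
\item{\bf (iii)} If $\pi$ is translation invariant, then $\mu$ is almost surely
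Gibbsian, for every $\beta$.
\end{description}
\end{thm}
In contrast to mean field, classes of size two matter, and the threshold itself
lies on the Gibbsian side even if the $r_*$-state transition is of first order.
Part (iii) was obtained in \cite{MVV} for classes of equal size away from first
order transitions, and in \cite{Ba} when no fuzzy spin value percolates.

Part (ii) rests on the following result. Here $\phi^0_{H,p,r}$ is the free
random-cluster measure on $H\subset\Z^d$, and $p_c(r)=1-e^{-2\beta_c(r)}$.

\begin{thm}\label{thm:slab}
Let $d\geq2$ and $r\geq2$ be integers and let $p\in(p_c(r),1)$. Then there is a
$K$ such that the sets ${\cal S}_N=([0,K]^{d-2}\times[0,N]^2)\cap\Z^d$ satisfy
\[
\inf_N\ \min_{x,y\in{\cal S}_N}\phi^0_{{\cal S}_N,p,r}(x\lr y)>0\,.
\]
\end{thm}
For $d\geq3$ this is Pisztora's conjecture \cite{P} for Potts models. Bodineau
\cite{Bo} proved it for $r=2$, and Severo \cite{Se} gave a shorter proof. Both
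use correlation inequalities of Ising type, as does the recent extension to
real-valued spins \cite{GKPPS}. For general $r$ the conjecture is listed as open
in \cite{HKl}. We replace these inequalities by Gaussian domination, and remove
the effect of the boundary by averaging over $p$.

For trees, we sharpen \cite[Thm.\ 1.1]{HK} to a criterion for individual
measures. It applies in particular to all extremal Gibbs measures and to the
free one.

\begin{thm}\label{thm:tree}
Let $\pi$ be a Gibbs measure for the $q$-state Potts model on a locally finite
tree, with $\beta>0$, and suppose that $\pi$ is a (possibly inhomogeneous)
tree-indexed Markov chain. The following are equivalent.
\begin{description}
\item{\bf (i)} The fuzzy Potts measure $\mu$ is Gibbsian.
\item{\bf (ii)} $\mu$ is a tree-indexed Markov chain.
\item{\bf (iii)} $\pi$ is invariant under every permutation of the spin values
that maps each class to itself.
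\end{description}
\end{thm}

Section \ref{sect:model} introduces the models, and Section \ref{sect:ql}
computes the conditional probabilities of the fuzzy model. Theorems
\ref{thm:tree}, \ref{thm:lattice} and \ref{thm:slab} are proved in Sections
\ref{sect:trees}, \ref{sect:lattice} and \ref{sect:slab}, respectively. The last
of these uses only Section \ref{sect:model}.

\section{The models}\label{sect:model}

\subsection{Potts and fuzzy Potts}

Let $G=(V,E)$ be infinite, connected and locally finite, and put
\[
p=1-e^{-2\beta}\,,\qquad v=e^{2\beta}-1=\frac p{1-p}\,.
\]
The $q$-state {\bf Potts model} gives $X\in\{1,\ldots,q\}^V$ the weight
$1+vI_{\{X(x)=X(y)\}}$ for each edge $\langle x,y\rangle$. A Gibbs measure is a
probability measure whose conditional distributions on finite sets are
proportional to the product of these weights.

Split $\{1,\ldots,q\}$ into classes $S_1,\ldots,S_s$ with $|S_k|=r_k$, and put
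$Y(x)=k$ when $X(x)\in S_k$. If $X$ has law $\pi$, then the law $\mu$ of $Y$ is
the corresponding {\bf fuzzy Potts measure}. Given $Y$, spins in different
classes do not interact. In particular, the spins on a finite component of
$\{Y=k\}$ then form an $r_k$-state Potts model with free boundary condition.

\subsection{The random-cluster model}

We identify $H\subset V$ with the subgraph it induces. For finite $H$ and
$r\geq1$, the measure $\phi^0_{H,p,r}$ gives a set $\omega$ of open edges a
probability proportional to $v^{|\omega|}r^{k(\omega)}$, where $k(\omega)$ is
the number of clusters. For infinite $H$ it is the increasing limit along finite
subsets.

On $\Z^d$, let $|x|$ be the supremum norm, $\L_n=\{x:|x|\leq n\}$ and
$\partial\L_n=\{x:|x|=n\}$. Let $\phi^{0,n}_{H,p,r}$ be the free measure on
$H\cap\L_n$, and let $\phi^{1,n}_{H,p,r}$ be the measure on $H\cap\L_n$ with all
vertices in $\partial\L_n$ identified. The latter decreases to a limit
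$\phi^1_{H,p,r}$, which does not depend on the centre of the boxes. We omit $H$
when $H=\Z^d$, and omit $p$ or $r$ when they are clear. Put
$\theta(p)=\phi^1_p(0\lr\infty)=\lim_n\phi^{1,n}_p(0\lr\partial\L_n)$. We use
the following facts, for which the general reference is \cite{Gr}.

\begin{description}
\item{\bf (F1)} These measures satisfy the FKG inequality. They increase with
$p$ and decrease with $r$, and $\phi^0_H$ increases with $H$. Given the edges
outside $\L_n$, the law inside lies between $\phi^{0,n}_H$ and $\phi^{1,n}_H$.
Given all other edges, an edge is open with probability between
$\tilde p=p/(p+r(1-p))$ and $p$.
\item{\bf (F2)} For integer $r$, take the $r$-state Potts model on $H$ with free
(constant) boundary condition, and open each edge whose endpoints agree
independently with probability $p$. The result has law $\phi^0_H$ ($\phi^1_H$).
On a finite graph, the spins are recovered by colouring the clusters
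independently and uniformly.
\item{\bf (F3)} On $\Z^d$, the measures $\phi^0_p$ and $\phi^1_p$ are ergodic,
have at most one infinite cluster, and coincide for all but countably many $p$.
We have $\theta(p)=0$ for $p<p_c(r)$ and $\theta(p)>0$ for $p>p_c(r)$. The
$r$-state Potts model has a unique Gibbs measure for $\beta<\beta_c(r)$, and
$p_c(r)$ is strictly increasing in $r$ \cite[Thm.\ 5.10]{Gr}.
\item{\bf (F4)} If $p_0<p_1$, then for some $\eps>0$ the measure $\phi^0_{p_1}$
dominates the union of a $\phi^0_{p_0}$-configuration and an independent
Bernoulli($\eps$) bond percolation \cite[Sect.\ 2.2]{Se}.
\item{\bf (F5)} For $d=2$, $p_c$ is the self-dual point \cite{BD}, and
$\phi^0_{p_c}(0\lr\infty)=0$ \cite[Thm.\ 6.17]{Gr}. For $p<p_c$ we have
$\phi^{1,n}_p(0\lr\partial\L_n)\leq e^{-cn}$ \cite{DRT}.
\end{description}
Throughout, $c$ and $C$ denote positive constants that do not depend on the
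scale.

\section{Gibbsianness and quasilocality}\label{sect:ql}

A measure on $\{1,\ldots,s\}^V$ is Gibbsian if and only if it is uniformly
nonnull and {\bf quasilocal} \cite[Thm.\ 2.12]{vEFS}. Quasilocality means that
its conditional probabilities on finite sets have versions that are continuous
in the product topology (and hence uniformly continuous). The measure is
{\bf almost surely Gibbsian} if it is uniformly nonnull and has versions that
are continuous at almost every point.

Fuzzy Potts measures inherit uniform nonnullness from the Potts model. Hence
cylinder sets have positive measure, and changing finitely many spins preserves
null sets. It suffices to consider single sites, since ratios of conditional
probabilities on a finite set are products of single-site ratios.

Let $O_x$ be the event that all edges at $x$ are closed. For
$\eta\in\{1,\ldots,s\}^V$ put $H_k(\eta)=\{y\neq x:\eta(y)=k\}$, and let
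$\eta^k$ be $\eta$ with the value at $x$ set to $k$. Define a probability kernel
by
\begin{equation}\label{eq:gamma}
\gamma_x(k|\eta)\propto\frac{r_k}{a_{r_k}(x,H_k(\eta))}\,,\qquad\mbox{where}\quad
a_r(x,H)=\phi^0_{H\cup\{x\},r}(O_x)\,.
\end{equation}
Note that $e^{-2\beta\deg x}\leq a_r\leq1$. For finite $H\not\ni x$, the
quantity $r/a_r(x,H)$ is the ratio of the partition functions of $H\cup\{x\}$
and $H$. Thus
\begin{equation}\label{eq:ratio}
\frac r{a_r(x,H)}=\E\sum_{i=1}^r\ \prod_{y\in H,\,y\sim x}
\bigl(1+vI_{\{X(y)=i\}}\bigr)\,,
\end{equation}
where $\E$ refers to the free $r$-state Potts model on $H$. Finally, let
\[
J_x=\exp\bigl(-2\beta\,\#\{y\sim x:X(y)=X(x)\}\bigr)\,.
\]
In the coupling (F2), $J_x$ is the conditional probability of $O_x$ given $X$.

\begin{lem}\label{lem:cond}
Let $\pi$ be any Gibbs measure and put $j_x(\eta)=\pi(J_x\,|\,Y=\eta)$. For
$\mu$-almost every $\eta$,
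\begin{equation}\label{eq:cond}
\mu\bigl(Y(x)=k\,\big|\,Y=\eta\mbox{ off }x\bigr)\propto\frac{r_k}{j_x(\eta^k)}\,.
\end{equation}
This conditional probability equals $\gamma_x(k|\eta)$ for almost every $\eta$
that is {\bf screened}, meaning that the component of $x$ in
$H_l(\eta)\cup\{x\}$ is finite for every $l$.
\end{lem}
{\bf Proof:} The factor $J_x$ cancels the weights of the edges at $x$. Hence
$\pi(J_xI_{\{X(x)=i\}}\,|\,X\mbox{ off }x)$ does not depend on $i$. Sum over
$i\in S_k$ and condition on $Y$ off $x$. This shows that the left-hand side of
(\ref{eq:cond}), multiplied by $j_x(\eta^k)/r_k$, does not depend on $k$. If
$\eta$ is screened, then $j_x(\eta^k)=a_{r_k}(x,H_k(\eta))$ by (F2). \Cox

\section{The fuzzy Potts model on trees}\label{sect:trees}

\subsection{Boundary laws}

We use the following description of Markov chain Gibbs measures
(\cite{Z}, \cite[Thm.\ 12.12]{Ge}). For $\pi$ as in Theorem \ref{thm:tree},
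there is a unique family of strictly positive probability vectors $m_{y\to x}$
on $\{1,\ldots,q\}$, indexed by the oriented edges, such that
\begin{equation}\label{eq:rec}
m_{y\to x}(i)\propto\prod_{z\sim y,\,z\neq x}\bigl(1+v\,m_{z\to y}(i)\bigr)
\end{equation}
and such that, for every finite connected $U$,
\begin{equation}\label{eq:bl}
\pi(X(U)=\xi)\propto\prod_{\langle x,y\rangle\subset U}
\bigl(1+vI_{\{\xi(x)=\xi(y)\}}\bigr)
\prod_{x\in U,\,z\notin U,\,z\sim x}\bigl(1+v\,m_{z\to x}(\xi(x))\bigr)\,.
\end{equation}
Thus condition (iii) holds exactly when every $m_{y\to x}$ is constant on every
class.

Fix a root and a class $S_k$. For $y$ other than the root, write $m_y$ for the
vector on the edge from $y$ to its parent. Call $y$ {\bf biased} if $m_y$ is not
constant on $S_k$. Let $u_y$ be the restriction of $m_y$ to $S_k$, normalized to
be a probability vector.

\subsection{Proofs}

We need two lemmas. The first adapts \cite[Lem.\ 4.6]{HK}.

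\begin{lem}\label{lem:sib}
Every biased vertex has two biased descendants that are siblings.
\end{lem}
{\bf Proof:} Put $R_y=\max u_y/\min u_y$. By (\ref{eq:rec}), a biased vertex $y$
has a biased child. If it has only one, say $z$, then
\[
R_y=\frac{1+v\max_{S_k}m_z}{1+v\min_{S_k}m_z}\,,
\]
so that $R_y-1\leq v$ and $R_y-1\leq p(R_z-1)$. If the lemma failed for $y$, we
could iterate this along an infinite ray and get $R_y-1\leq p^nv$ for all $n$.
Then $y$ would not be biased. \Cox

\begin{lem}\label{lem:orth}
Suppose that $\mu$ is Gibbsian and that neither of $y,y'$ is a descendant of the
other, with $y\neq y'$. Then $\sum_{i\in S_k}u_y(i)u_{y'}(i)=1/r_k$.
\end{lem}
{\bf Proof:} On a tree, (\ref{eq:ratio}) gives
$\gamma_x(l|\eta)\propto r_l(1+v/r_l)^{n_l}$, where $n_l$ is the number of
neighbours of $x$ with value $l$. In particular $\gamma_x$ is continuous. The
screened configurations form an open set. This set is dense, because all
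vertices at a given large distance from $x$ can be given values different from
those of their neighbours towards $x$. By Lemma \ref{lem:cond}, the continuous
version of the conditional probability at $x$ is therefore $\gamma_x$.

Write $r=r_k$ and fix $l\neq k$. Let $W$ be the interior of the path from $y$ to
$y'$, let $t=|W|$, and let $x\in W$ be the parent of $y$. Let $N$ consist of the
neighbours of $W$ outside $W\cup\{y,y'\}$, and let $N'$ consist of the
neighbours of $N$ outside $W$. Let $F$ be the event that $Y=k$ on
$(W\setminus\{x\})\cup\{y,y'\}\cup N$ and $Y=l$ on $N'$. By the first paragraph,
\begin{equation}\label{eq:free}
\frac{\mu(Y(x)=k,\,F)}{\mu(Y(x)=l,\,F)}=\frac r{r_l}\Bigl(1+\frac vr\Bigr)^{\deg x}.
\end{equation}

We now compute the same ratio from (\ref{eq:bl}), with
$U=W\cup\{y,y'\}\cup N\cup N'$. The vertices of $N'$ contribute the same factor
to numerator and denominator. A vertex of $N$ contributes $r+v$ if its neighbour
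in $W$ has class $k$, and $r$ otherwise. By (\ref{eq:rec}), $y$ and $y'$ carry
weights proportional to $u_y$ and $u_{y'}$.

The $r\times r$ matrix $(1+vI_{\{i=j\}})$ has eigenvalue $r+v$ on constant
vectors and $v$ on their orthogonal complement. Put $\lambda=v/(r+v)$ and
$\kappa=\sum_iu_y(i)u_{y'}(i)-1/r$. The path from $y$ to $y'$ then contributes
$(r+v)^{t+1}(1/r+\lambda^{t+1}\kappa)$ to the numerator and $r_l(r+v)^{t-1}$ to
the denominator. So the ratio equals the right-hand side of (\ref{eq:free})
times $1+r\lambda^{t+1}\kappa$, and $\kappa=0$. \Cox

\pf{Proof of Theorem \ref{thm:tree}} Under (iii), the probability of a
transition from $i$ into a given class depends only on the class of $i$. Hence
$Y$ is a Markov chain, as in \cite{HK,KR}. A Markov chain is a Markov random
field, so (ii) implies (i).

Suppose that (i) holds and (iii) fails. Then there is a biased vertex, for a
suitable class and root. Repeated use of Lemma \ref{lem:sib} gives $r_k$ biased
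vertices, none of which descends from another. By Lemma \ref{lem:orth}, the
corresponding nonzero vectors $u_y-1/r_k$ are pairwise orthogonal. This is
impossible, since they lie in the $(r_k-1)$-dimensional space of vectors with
sum zero. \Cox

\pf{Remark} The free measure always satisfies (iii). When there are several
Gibbs measures, the one with spin $i$ boundary condition satisfies (iii) only if
$\{i\}$ is a class. This recovers \cite[Thm.\ 1.1]{HK}.

\section{The fuzzy Potts model on $\Z^d$}\label{sect:lattice}

\subsection{The threshold}

Besides Theorem \ref{thm:slab} we use two propositions. The first is proved in
Section \ref{sect:typical}. The second is a known consequence of (F5) and of the
infrared bound (cf.\ \cite{ADS}), and we recall its proof in Section
\ref{sect:gauss}.

\begin{prop}\label{prop:as}
Let $\pi$ be a translation invariant Gibbs measure on $\Z^d$. Then $\gamma_x$ is
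a version of the conditional probability of $\mu$ at $x$, and it is continuous
at $\mu$-almost every $\eta$.
\end{prop}

\begin{prop}\label{prop:crit}
For all integers $d\geq2$ and $r\geq2$ we have $\phi^0_{p_c(r),r}(0\lr\infty)=0$.
\end{prop}

\noindent{\bf Proof of Theorem \ref{thm:lattice} from Theorem \ref{thm:slab} and
Propositions \ref{prop:as} and \ref{prop:crit}:} Part (iii) is contained in
Proposition \ref{prop:as}.

For (i), note that $\beta\leq\beta_c(r_*)<\beta_c(q)$. So $\pi$ is the unique
Gibbs measure and is translation invariant. By Proposition \ref{prop:as} it
suffices to show that $\gamma_0$ is continuous everywhere. By Proposition
\ref{prop:crit}, $\eps_n=\phi^0_{p,r_*}(0\lr\partial\L_n)$ tends to $0$. We
claim that for all $r\geq r_*$ and all $H$,
\begin{equation}\label{eq:unif}
(1-\eps_n)\,a_r(0,H\cap\L_n)\leq a_r(0,H)\leq a_r(0,H\cap\L_n)\,.
\end{equation}
The upper bound is (F1). For the lower bound we may take $H$ finite. Under
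$\phi^0_{H\cup\{0\},r}$, let $U$ be the set of vertices that are not connected
to $H\setminus\L_n$. By (F1), $0\in U$ with probability at least $1-\eps_n$.
Given $U$, the edges in $U$ have law $\phi^0_U$. If $0\in U$, then $O_0$ has
conditional probability $a_r(0,U)\geq a_r(0,H\cap\L_n)$. This proves
(\ref{eq:unif}). Since $a_1(0,H)$ depends only on the neighbours of $0$, the
kernel $\gamma_0$ is continuous.

For (ii) we use a construction of the kind found in \cite{H,Ba}. Choose $k$ with
$r_k=r_*=:r$, and $l\neq k$. Let $e_1,\ldots,e_d$ be the unit vectors, and let
${\cal S}_N$, $N\geq3$, be as in Theorem \ref{thm:slab}. Let $U_N$ be the union
of $\{\pm e_1,\ldots,\pm e_d\}$, the set $2e_1+{\cal S}_N$, and the mirror image
of that set in the hyperplane $\{x_1=0\}$. Put
\[
U_N'=U_N\cup\{Ne_d-e_1,\ Ne_d,\ Ne_d+e_1\}\,.
\]
For $H\in\{U_N,U_N'\}$, let $Z_H$ be the cylinder set on which $Y=k$ on $H$ and
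$Y=l$ on the rest of $\L_{N+K+3}\setminus\{0\}$. All configurations in $Z_H$ are
screened, and the vertices $\pm e_j$, $j\geq2$, are isolated in $H$. By Lemma
\ref{lem:cond}, (\ref{eq:ratio}) and (F2), the conditional probability of
$Y(0)=k$ almost everywhere on $Z_H$ equals $w_H/(w_H+q-r)$, where
\[
w_H=\Bigl(1+\frac vr\Bigr)^{2d-2}
\Bigl(r+2v+\frac{v^2}r+v^2\,\frac{r-1}r\,\phi^0_{H,r}(e_1\lr-e_1)\Bigr)\,.
\]
The connection probability is $0$ for $H=U_N$. For $H=U_N'$, the vertices $e_1$
and $-e_1$ are connected if $\pm2e_1\lr\pm2e_1+Ne_d$ in the respective slabs and
six further edges are open. By Theorem \ref{thm:slab} and (F1), this has
probability at least $c^2\tilde p^6$ for all $N$.

So the conditional probabilities on the two cylinders differ by an amount that
does not depend on $N$. Both cylinders have positive measure, and they agree on
$\L_{N-1}$. Hence no version is uniformly continuous. \Cox

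\subsection{Typicality of continuity points}\label{sect:typical}

We use the variational principle in the following form \cite[Thm.\ 15.37]{Ge}.
Let $\pi$ and $\pi'$ be translation invariant, with $\pi$ a Gibbs measure. If
the relative entropy of $\pi'$ with respect to $\pi$ in $\L_n$ is $o(n^d)$, then
$\pi'$ is a Gibbs measure for the same interaction.

\pf{Proof of Proposition \ref{prop:as}} Fix $k$ and $b\in\{0,1\}$, and sample
$X$ from $\pi$. Given $Y$, replace the spins on $\{Y=k\}$ by an independent
sample of the Potts model on this subgraph with state space $S_k$. Use the free
boundary condition if $b=0$, and a fixed constant boundary condition if $b=1$.
The resulting law $\pi'$ is translation invariant and has the same fuzzy measure
$\mu$.

Under both $\pi$ and $\pi'$, the conditional law of $X(\L_n)$ given $Y$ and the
spins outside $\L_n$ is proportional to the Potts weights on the configurations
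compatible with $Y$. The boundary terms change these probabilities by a factor
at most $e^{Cn^{d-1}}$ in either direction. Averaging, we get
\[
\pi'(X(\L_n)=\xi)\leq e^{2Cn^{d-1}}\pi(X(\L_n)=\xi)\qquad\mbox{for all }\xi\,.
\]
Hence $\pi'$ is a Gibbs measure.

Let $j_x'$ be defined from $\pi'$ as in Lemma \ref{lem:cond}, and fix $l\neq k$.
By (\ref{eq:cond}), the ratio $j_x(\eta^k)/j_x(\eta^l)$ is determined by $\mu$,
so it equals $j'_x(\eta^k)/j'_x(\eta^l)$. The spins of class $l$ were not
changed, so $j_x'(\eta^l)=j_x(\eta^l)$. Hence $j_x'(\eta^k)=j_x(\eta^k)$. With
$H=H_k(\eta)\cup\{x\}$, (F2) gives $j'_x(\eta^k)=\phi^b_{H,r_k}(O_x)$. Since $b$
was arbitrary,
\begin{equation}\label{eq:equal}
j_x(\eta^k)=\phi^0_{H,r_k}(O_x)=\phi^1_{H,r_k}(O_x)
\end{equation}
for almost every $\eta$ and all $k$. The first equality shows that $\gamma_x$ is
a version of the conditional probability. If $\eta'=\eta$ on $\L_n$ and $n>|x|$,
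then (F1) gives
\[
\phi^{1,n}_{H,r_k}(O_x)\leq a_{r_k}(x,H_k(\eta'))\leq\phi^{0,n}_{H,r_k}(O_x)\,.
\]
So the second equality in (\ref{eq:equal}) gives continuity at $\eta$. \Cox

\section{Slab percolation}\label{sect:slab}

Fix an integer $r\geq2$. Until Section \ref{sect:renorm} we assume $d\geq3$. We
first show that a certain local connection event holds with superpolynomially
high probability in infinite volume. We then transfer this estimate to a free
box of polynomial size, and finally renormalize.

\subsection{Gaussian domination}\label{sect:gauss}

Let $\Delta$ be the positive semidefinite graph Laplacian and let $g$ be its
Green function on $\Z^d$, so that $0<g(x)\leq C(1+|x|)^{2-d}$. For finite
nonempty $A$ put
\[
{\cal E}(A)=|A|^{-2}\sum_{x,y\in A}g(x-y)\,.
\]
A cube of side $n$ has ${\cal E}\leq Cn^{2-d}$.

Gaussian domination \cite{FSS,Bi} is the following statement. Give spins
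$\sigma_x\in\R^r$ on a torus of even side any common compactly supported a
priori law. Then the partition function with weights
$\exp(-\beta\sum_{\langle x,y\rangle}\|\sigma_x-\sigma_y+h_x-h_y\|_2^2)$ is
largest at $h=0$. Its second-order consequence, the infrared bound, was applied
to the random-cluster model in \cite{DT}. We need the full exponential bound.

\begin{lem}\label{lem:gauss}
Suppose that $\phi^0_p=\phi^1_p=:\phi$, and let $\theta=\theta(p)$.
\begin{description}
\item{\bf (a)} If $\theta>0$, then the infinite cluster $C_\infty$ satisfies
\[
\phi\Bigl(|A\cap C_\infty|\leq\tfrac34\theta|A|\Bigr)\leq
2\exp\Bigl(-\frac{\beta\theta^2}{16r^2{\cal E}(A)}\Bigr)\,.
\]
\item{\bf (b)} If $\theta=0$, then
$|A|^{-2}\sum_{x,y\in A}\phi(x\lr y)\leq r{\cal E}(A)/\beta$.
\end{description}
\end{lem}
{\bf Proof:} The Potts model is the case where $\sigma_x$ is the $X(x)$'th unit
vector of $\R^r$. Put $\tau_x=I_{\{X(x)=1\}}$. Let $f$ have sum zero, and take
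$h$ in the first coordinate direction with $f=-2\beta\Delta h$. Expanding the
square gives, on the torus,
\begin{equation}\label{eq:gd}
\E\,e^{\langle f,\tau\rangle}\leq
\exp\bigl(\langle f,\Delta^{-1}f\rangle/4\beta\bigr)\,.
\end{equation}

Fix $f$ of finite support and let the torus grow. In Fourier variables,
$\langle f,\Delta^{-1}f\rangle$ is a Riemann sum of a bounded function that is
continuous off the origin. It converges to $\sum_{x,y}f(x)f(y)g(x-y)$. By (F1),
the random-cluster measure on the torus converges to $\phi$. The law of the
partition of a finite set into clusters converges too. Indeed, by uniqueness of
the infinite cluster, the $\phi$-probability that two given points both reach
$\partial\L_n$ without being connected in $\L_n$ tends to $0$. So (\ref{eq:gd})
holds on $\Z^d$ for the spins obtained by colouring all clusters of $\phi$
independently and uniformly.

Write $\tau_A$ for the average of $\tau$ over $A$. By ergodicity, and by the
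independent colouring of the finite clusters, $\tau_{\L_N}$ converges in
probability to
\[
\bar\tau=\frac{1-\theta}r+\theta\,I_{\{C_\infty\mbox{\scriptsize\ has colour }1\}}\,.
\]
Taking $f=t(I_A/|A|-I_{\L_N}/|\L_N|)$ and $N\to\infty$, we obtain
\begin{equation}\label{eq:gd2}
\E\,e^{t(\tau_A-\bar\tau)}\leq\exp\bigl(t^2{\cal E}(A)/4\beta\bigr)
\qquad\mbox{for all }t\in\R\,.
\end{equation}
If $\theta=0$, the terms of order $t^2$ give
${\rm Var}(\tau_A)\leq{\cal E}(A)/2\beta$. Since
${\rm Cov}(\tau_x,\tau_y)=(r-1)r^{-2}\phi(x\lr y)$, this proves (b).

Let $B$ be the event in (a). Condition on an edge configuration in $B$ and on
$C_\infty$ not having colour $1$. The latter has conditional probability at
least $1/2$. The conditional mean of $\tau_A-\bar\tau$ is then at least
$\delta=\theta/4r$. By Jensen's inequality, the left-hand side of (\ref{eq:gd2})
is at least $\frac12\phi(B)e^{t\delta}$ for $t>0$. The choice
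$t=2\beta\delta/{\cal E}(A)$ proves (a). \Cox

\pf{Proof of Proposition \ref{prop:crit}} For $d=2$ this is in (F5), so let
$d\geq3$. The function $p\mapsto\phi^0_p(x\lr y)$ is a supremum of continuous
increasing functions, and hence left-continuous. So the bound in Lemma
\ref{lem:gauss}(b) holds for $\phi^0_{p_c}$. By FKG and uniqueness of the
infinite cluster, its left-hand side is at least $\phi^0_{p_c}(0\lr\infty)^2$.
Take $A=\L_n$ and let $n\to\infty$. \Cox

\subsection{Local connections in infinite volume}

Fix $p_0>p_c$ with $\phi^0_{p_0}=\phi^1_{p_0}$, and put $\theta=\theta(p_0)$.
For $u\in\Z^d$ let $B_u=nu+\{0,\ldots,n-1\}^d$. Let $G_n$ be the increasing
event that some cluster of the configuration restricted to $\L_{4n}$ has more
than $\frac34\theta n^d$ vertices in $B_0$ and in each $B_u$ with $u\sim0$.

\begin{lem}\label{lem:local}
For every $p_1>p_0$ and all large $n$, we have
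$\phi^0_{p_1}(G_n^c)\leq\exp(-(\log n)^3)$.
\end{lem}
Step 1 below balances entropy against capacity, as is common for the Gaussian
free field and random interlacements (see, e.g., \cite{R}). Step 3 is a version
of the sprinkling argument of Benjamini and Tassion \cite{BT}, which was brought
to the random-cluster model in \cite{Se}.

\pf{Proof} Let $\omega$ have law $\phi^0_{p_0}$, with infinite cluster
$C_\infty$, and let $\zeta$ be an independent Bernoulli($\eps$) percolation. By
(F4) it suffices to prove the bound for $\omega\cup\zeta$. Put
\[
\ell=\lceil\sqrt{\log n}\,\rceil\,,\qquad M=\ell^8\,,\qquad
Q_z=\ell z+\{0,\ldots,\ell-1\}^d\,.
\]
Call $z\in\Z^d$ {\bf empty} if $Q_z\cap C_\infty=\emptyset$.

\smallskip\noindent{\em Step 1: paths of empty sites are short.} Let ${\cal A}$
be the event that no nearest-neighbour path of empty sites starts at some
$z_0\in\L_{5n}$ and reaches distance $M$ from $z_0$. Such a path contains empty
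sites $z_1,\ldots,z_M$ with $|z_j-z_0|=j$. For $x\in Q_{z_i}$ we have
$\sum_{y\in Q_{z_j}}g(x-y)\leq C\ell^2/(1+|i-j|)$. So the union $A$ of the cubes
$Q_{z_1},\ldots,Q_{z_M}$ satisfies
\[
{\cal E}(A)\leq\frac{C\ell^2\log M}{M\ell^d}\leq\frac{C'\log\ell}{M\ell}\,.
\]
Lemma \ref{lem:gauss}(a) and a union bound give, for large $n$,
\begin{equation}\label{eq:A}
\P({\cal A}^c)\leq2|\L_{5n}|(2M+1)^{dM}\exp(-cM\ell/\log\ell)
\leq e^{-M}\leq e^{-(\log n)^4}.
\end{equation}

\smallskip\noindent{\em Step 2: separating shells.} Fix $\omega\in{\cal A}$ and
$1\leq j\leq4n$. Consider the component containing $\L_j$ of the union of $\L_j$
and the empty sites. It is contained in $\L_{j+M}$. Let $\Sigma_j$ be its
exterior boundary, that is, the set of sites that are adjacent to the component
and can be joined to infinity while avoiding it.

The exterior boundary of a finite connected subset of $\Z^d$ is connected under
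steps of supremum norm one \cite{DP,T}. Moreover,
$\Sigma_j\subset\L_{j+M+1}\setminus\L_j$ contains no empty site, and it meets
every path from $\L_j$ to the complement of $\L_{j+M+1}$. Hence the set
$P_j=C_\infty\cap\bigcup_{z\in\Sigma_j}Q_z$ has the following properties.
\begin{description}
\item{\bf (a)} It is connected under steps of supremum norm at most $2\ell$.
\item{\bf (b)} It meets every path in $C_\infty$ from $\L_{\ell j}$ to
$\{x:|x|\geq\ell(j+M+2)\}$.
\item{\bf (c)} Its $2\ell$-neighbourhood lies in the shell
$T_j=\{x:\ell(j-2)<|x|<\ell(j+M+4)\}$.
\end{description}

\smallskip\noindent{\em Step 3: sprinkling.} Keep $\omega\in{\cal A}$ fixed. Let
$i_*=\lceil\log_2|\L_{4n}|\rceil$ and $V_i=\L_{4n-i\lfloor\sqrt n\rfloor}$ for
$0\leq i\leq i_*$. For large $n$ we have $V_{i_*}\supset\L_{2n}$, and each
annulus $V_i\setminus V_{i+1}$ contains at least $n^{1/3}$ disjoint shells $T_j$.

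Let $\omega_i$ consist of the edges of $\omega$ inside $\L_{4n}$ and the edges
of $\zeta$ inside $V_0\setminus V_i$. Let ${\cal C}_i$ be the set of clusters of
$\omega_i$ that meet $C_\infty\cap V_i$, and let ${\cal C}'_i\subset{\cal C}_i$
consist of those that meet $C_\infty\cap V_{i+1}$. Every member of
${\cal C}_{i+1}$ contains a member of ${\cal C}_i'$. In particular,
$|{\cal C}_{i+1}|\leq1$ if $|{\cal C}'_i|\leq1$.

Condition on $\omega_i$, suppose that $|{\cal C}'_i|\geq2$, and take
$D\in{\cal C}_i'$. Each member of ${\cal C}_i'$ contains a path in $C_\infty$
from $V_{i+1}$ to $\partial\L_{4n}$. So by (b), for each of the shells $T_j$
above, $P_j$ has points both in $D$ and outside $D$. By (a), two such points lie
within distance $2\ell$ of each other, and the second belongs to another member
of ${\cal C}_i$. By (c), they are joined by a lattice path in $T_j$ with at most
$2d\ell$ edges.

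These paths are disjoint for different shells, and their states in $\zeta$ are
independent of $\omega_i$. Since $\eps^{2d\ell}=n^{-o(1)}$, the conditional
probability that some $D\in{\cal C}_i'$ is not joined in $\omega_{i+1}$ to
another member of ${\cal C}_i$ is at most
\[
|\L_{4n}|\,(1-\eps^{2d\ell})^{n^{1/3}}\leq\exp(-n^{1/4})\,.
\]
Outside this event, $|{\cal C}_{i+1}|\leq\max\{1,|{\cal C}_i|/2\}$. As
$|{\cal C}_0|\leq2^{i_*}$, we get $|{\cal C}_{i_*}|\leq1$ except with
probability at most $i_*\exp(-n^{1/4})$. In that case $C_\infty\cap\L_{2n}$ lies
in a single cluster of $\omega\cup\zeta$ restricted to $\L_{4n}$.

\smallskip
Finally, the $2d+1$ cubes in the definition of $G_n$ lie in $\L_{2n}$. By Lemma
\ref{lem:gauss}(a), each of them contains more than $\frac34\theta n^d$ vertices
of $C_\infty$, except with probability at most $2e^{-cn}$. Together with
(\ref{eq:A}) and Step 3, this proves the lemma. \Cox

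\subsection{From infinite volume to a free box}

The next lemma combines a quantitative form of the convexity argument behind
(F3) with the Hamming distance inequality of Grimmett and Piza \cite{GP}.

\begin{lem}\label{lem:transfer}
Let $0<p_1<p_2<1$. Let $D_n$ be nonempty decreasing events that depend on the
edges in $\L_{4n}$ and satisfy $\phi^0_{p_1}(D_n)\leq\exp(-(\log n)^3)$ for
large $n$. Then, with $L=2n^{d+1}$ and $n$ large,
\[
\phi^{0,L}_{p_2}(D_n)\leq\exp(-c(\log n)^{3/2})\,.
\]
\end{lem}
{\bf Proof:} Let $h(\omega)$ be the least number of edges that must be closed to
bring $\omega$ into $D_n$, and put $k=\lceil(\log n)^{3/2}\rceil$. For a fixed
edge set $F$, (F1) gives
$\phi^0_{p_1}(\omega\setminus F\in D_n)\leq(1-p_1)^{-|F|}\phi^0_{p_1}(D_n)$.
Summing over the sets $F$ of at most $k$ edges in $\L_{4n}$, we get
\begin{equation}\label{eq:robust}
\phi^0_{p_1}(h\leq k)\leq(Cn^d)^k\exp(-(\log n)^3)\longrightarrow0\,.
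\end{equation}

Put $N=L/2$, $\bar p=(p_1+p_2)/2$ and $t=\log(p/(1-p))$. Let $Z^0$ and $Z^1$ be
the partition functions of $\phi^{0,N}_p$ and $\phi^{1,N}_p$. Then
$r^{-|\partial\L_N|}\leq Z^1/Z^0\leq1$, and
\[
\frac d{dt}\log\frac{Z^1}{Z^0}=\phi^{1,N}_p(|\omega|)-\phi^{0,N}_p(|\omega|)\,.
\]
So there is a $p'\in[p_1,\bar p]$, depending on $n$, at which the right-hand
side is at most $CN^{d-1}$. In a monotone coupling of $\phi^{0,N}_{p'}$ and
$\phi^{1,N}_{p'}$, this is the expected number of edges on which the two
configurations differ.

The box $\L_N$ contains at least $c(N/n)^d$ disjoint translates of $\L_{4n}$. On
one of them, say $x+\L_{4n}$, the configurations therefore agree except with
probability at most $Cn^d/N=C/n$. Now $\{h>k\}$ is increasing,
$\phi^{1,N}_{p'}$ dominates the restriction of the translation invariant measure
$\phi^0_{p_1}$, and $\L_N-x\subset\L_L$. With (F1) and (\ref{eq:robust}), this
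gives for all $p\in[\bar p,p_2]$ and large $n$
\begin{equation}\label{eq:half}
\phi^{0,L}_p(h>k)\geq\phi^0_{p_1}(h>k)-C/n\geq1/2\,.
\end{equation}

Opening an edge raises $h$ by at most one, so $|\omega|-h(\omega)$ is
increasing. Since $h=0$ on $D_n$, FKG gives
$\phi^{0,L}_p(|\omega|\mid D_n)\leq\phi^{0,L}_p(|\omega|-h)$. By
(\ref{eq:half}),
\[
\frac d{dt}\log\phi^{0,L}_p(D_n)
=\phi^{0,L}_p(|\omega|\mid D_n)-\phi^{0,L}_p(|\omega|)
\leq-\phi^{0,L}_p(h)\leq-\frac k2
\]
for $p\in[\bar p,p_2]$. Integration over this interval completes the proof. \Cox

\subsection{Renormalization}\label{sect:renorm}

We now allow $d=2$ as well. The gluing of clusters by their density in the next
proof follows Pisztora \cite{P}.

\begin{lem}\label{lem:block}
Let $d\geq2$ and $p>p_c$. There is a $p_2\leq p$ such that for every $\delta>0$
one can find $L$ and events $A_z$, $z\in\Z^d$, with the following properties.
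\begin{description}
\item{\bf (a)} $A_z$ depends only on the edges in $Lz+\L_{2L}$.
\item{\bf (b)} $A_z$ has probability at least $1-\delta$ under the
random-cluster measure on $Lz+\L_{4L}$ with parameter $p_2$ and any boundary
condition.
\item{\bf (c)} If $A_z$ occurs for all $z$ on a nearest-neighbour path from $z'$
to $z''$, then $Lz'+\L_{2L}$ is connected to $Lz''+\L_{2L}$ inside the union of
the boxes $Lz+\L_{2L}$.
\end{description}
\end{lem}
{\bf Proof:} For $d=2$ take $p_2=p$. Let $A_z$ be the event that the two
rectangles $Lz+[-2L,2L]\times[-L,L]$ and $Lz+[-L,L]\times[-2L,2L]$ are both
crossed in the long direction. Properties (a) and (c) are clear. If $A_z$ fails,
then a dual path crosses one of the rectangles in the short direction. The dual
model is subcritical, so by (F1) and (F5) this has probability at most
$CL^2e^{-cL}$ for every boundary condition.

Let $d\geq3$. Choose $p_0\in(p_c,p)$ with $\phi^0_{p_0}=\phi^1_{p_0}$, and put
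$\theta=\theta(p_0)$. Choose $m$ with
$\phi^{1,m}_{p_0}(0\lr\partial\L_m)<\frac54\theta$. By continuity the same
inequality holds at some $p_2\in(p_0,p)$. Let $n$ be large and $L=2n^{d+1}$.

Let $G(u)$ be the translate of $G_n$ by $nu$. Let $F(u)$ be the event that fewer
than $\frac32\theta n^d$ vertices $y\in B_u$ are connected to $y+\partial\L_m$.
Define $A_z$ as the event that $G(u)$ and $F(u)$ occur for all $u$ with
$nu\in Lz+\L_L$. Then (a) holds.

For (b), note that $G(u)$ is increasing and that $nu+\L_L\subset Lz+\L_{4L}$.
Apply (F1) and Lemmas \ref{lem:local} and \ref{lem:transfer}, with any
$p_1\in(p_0,p_2)$. They show that $G(u)$ fails with probability at most
$\exp(-c(\log n)^{3/2})$. As $y$ ranges over one residue class modulo $2m+1$,
the boxes $y+\L_m$ are disjoint. By (F1), the indicators of the events
$\{y\lr y+\partial\L_m\}$ are then dominated by independent Bernoulli variables
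with mean less than $\frac54\theta$. Hoeffding's inequality in each residue
class shows that $F(u)$ fails with probability at most $Ce^{-cn^d}$. The number
of sites $u$ is polynomial in $n$, so (b) holds for large $n$.

For (c), fix a cluster witnessing $G(u)$ for each $u$ for which this event
occurs. Suppose that $u\sim u'$ and that $G(u)$, $G(u')$ and $F(u)$ occur. Both
witnesses have more than $\frac34\theta n^d$ vertices in $B_u$. For large $n$
this number exceeds $|\L_m|$, so each such vertex $y$ is connected to
$y+\partial\L_m$. By $F(u)$, the two witnesses share a vertex. Applying this
along the segments between consecutive points $Lz$ gives (c). \Cox

\pf{Proof of Theorem \ref{thm:slab}} By monotonicity it suffices to work at the
parameter $p_2$ of Lemma \ref{lem:block}. Take $\delta$ small and $K=8L$. The
finitely many $N<8L$ cause no difficulty, so let $N\geq8L$. The sites $z$ with
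$Lz+\L_{4L}\subset{\cal S}_N$ form a two-dimensional square $\Pi$.

By (a) and (b), under $\phi^0_{{\cal S}_N}$ each $A_z$, $z\in\Pi$, has
conditional probability at least $1-\delta$ given the events $A_{z'}$ with
$|z-z'|>6$. By \cite{LSS}, the indicators of these events dominate independent
site percolation on $\Pi$ with a density that tends to $1$ as $\delta\to0$. For
small $\delta$, the Peierls argument shows that any two sites of $\Pi$ are
connected in this percolation with probability at least some $c>0$, whatever the
size of $\Pi$.

Given $x,y\in{\cal S}_N$, choose $z',z''\in\Pi$ with $|x-Lz'|\leq5L$ and
$|y-Lz''|\leq5L$. By (c), the boxes $Lz'+\L_{2L}$ and $Lz''+\L_{2L}$ are
connected with probability at least $c$. If in addition all edges of
${\cal S}_N$ in $Lz'+\L_{5L}$ and $Lz''+\L_{5L}$ are open, then $x\lr y$. By
FKG, $\phi^0_{{\cal S}_N}(x\lr y)\geq c\,\tilde p^{\,CL^d}$, and this bound does
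not depend on $N$, $x$ or $y$. \Cox

\subsection{Discussion}

The proof of Theorem \ref{thm:slab} uses that $r$ is an integer only in Lemma
\ref{lem:gauss}. For non-integer $r>1$ and $d\geq3$ we do not prove slab
percolation, although a bound like Lemma \ref{lem:gauss}(a) would suffice. Such
cluster weights do not occur in the fuzzy Potts model, but they do occur in the
divide and colour models of \cite{Ba}.

\end{document}
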